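# Manifolds of bounded geometry have triangulations with $n^{O(n)}$ simplices per unit volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed Riemannian $n$-manifold with $|\sec|\le1$ and injectivity radius at least $1$ has a smooth triangulation with at most $n^{O(n)}\operatorname{vol}(M)$ simplices. This is optimal up to the constant in the exponent. We also reconstruct Euclidean submanifolds up to homeomorphism, with a size bound of the same form, from noisy samples whose sampling radius is only polynomially small in $n$.

## 1. The problem and the results

Let $T(n)$ be the least constant such that every closed Riemannian $n$-manifold with $|\sec|\le 1$ and $\operatorname{inj}\ge1$ has a smooth triangulation with at most $T(n)\operatorname{vol}(M)$ simplices. How fast does $T(n)$ grow?

**Previous results.** The finiteness of $T(n)$ is classical; see [CMS, Bo]. The best explicit result we know for Riemannian manifolds is due to Boissonnat, Dyer and Ghosh [BDG, Theorem 3]. It requires a net of radius $2^{-\Theta(n^3)}$ and yields $T(n)\le 2^{O(n^4)}$.

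For submanifolds of $\mathbb R^N$, the tangential Delaunay complex [BG, BCY] has a complexity bound of $2^{O(n^2)}$ per sample point. Its guarantees, like those of the flat Delaunay complex [AL] and the quantified Whitney method [BKW1], require a mesh size that is at least exponentially small in the dimension.

Polynomially small mesh size is known to suffice for well-conditioned regular zero sets [BKW2], but these have trivial normal bundle. Other methods recover the homotopy type [NSW] or an implicit model [CC], without a triangulation of the manifold.

Throughout, $n\ge2$ and $\kappa=C_0n$, where $C_0$ is a sufficiently large absolute integer.

**Theorem 1.** Every closed Riemannian $n$-manifold with $|\sec|\le1$ and $\operatorname{inj}\ge 1$ has a smooth triangulation with at most $\kappa^{50n}\operatorname{vol}(M)$ simplices, in which each vertex belongs to at most $\kappa^{33n}$ simplices. Moreover,
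$$(n-1)!/\pi\le T(n)\le (C_0n)^{50n}.$$
Thus $T(n)=n^{\Theta(n)}$.

The upper bound is the new result. The lower bound follows from work of Gromov and Thurston.

**Theorem 2.** Let $M\subset\mathbb R^N$ be a closed $C^2$ submanifold of dimension $n$ and reach at least $\tau$. Let $X$ be a finite set within Hausdorff distance $\kappa^{-35}\tau$ of $M$. From $X,n,\tau$ one can compute a linearly embedded simplicial complex $K\subset \mathbb R^N$ such that:

- the nearest-point projection $K\to M$ is a homeomorphism;
- $K$ has at most $\kappa^{59n}\operatorname{vol}(M)/\tau^n$ simplices.

The expected time is $n^{O(n)}N|X|^2$ on a real RAM with square roots and uniform random numbers.

We do not claim that the simplices are thick or Delaunay, or that the vertices belong to $X$. The exponents are not optimized.

**Method.** We start from the idea of Attali and Lieutier [AL], which builds on [BG, BDG, BCY]. They compare flat local pictures of a manifold, which differ only to second order. They protect these pictures against degeneracy with the Lovász local lemma, and obtain a triangulation because the pictures then agree at every point.

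Excluding all degeneracies in this way leaves an exponentially small margin. We tolerate up to $2n$ simultaneous near-coincidences, which allows a polynomial margin. The pictures then need not agree, so we force agreement by a piecewise linear correction. The weaker protection controls the complexity of that correction.

Working chart by chart goes back to Whitehead [W]. Our covering argument follows Erdős–Rogers and Füredi–Kang [FK]. Random offsets were used to count the pieces of composed piecewise linear maps by Hanin and Rolnick [HR].

## 2. Flat atlases

The letter $C$ denotes absolute constants independent of $C_0$, and $a\asymp b$ means $a/C\le b\le Ca$. All inequalities hold once $C_0$ is large enough. Put
$$R=m=\kappa^2,\quad w=\kappa^{-1},\quad L=\kappa^4,\quad h=w/L=\kappa^{-5},\quad \delta=\kappa^{-26},\quad\eta=\kappa^{-29}.$$
Write $\operatorname{lip}_x f$ for the infimum of the Lipschitz constants of $f$ over neighbourhoods of $x$. A superscript $a\in\{1,\dots,n\}$ denotes a coordinate, and $t_+=\max(t,0)$.

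Let $M$ be a closed $C^r$ manifold, $1\le r\le\infty$, with a compatible distance $d$. A **flat atlas** consists of the following data.

1. A finite set $P\subset M$ that is $1$-dense and $\frac12$-separated.
2. For each $p\in P$, a $2$-bi-Lipschitz $C^r$ chart $\psi_p:B(p,R)\to\mathbb R^n$ with $|\psi_p(p)|\le1$.
3. A symmetric relation on $P$ with $d(p,q)\le R/4\Rightarrow p\sim q\Rightarrow d(p,q)\le R/2$.
4. For $p\sim q$, a $1$-Lipschitz affine map $A_{qp}$, with $A_{pp}=\mathrm{id}$, such that on $B(p,R)\cap B(q,R)$,
$$|\psi_q-A_{qp}\psi_p|\le\eta,\qquad \operatorname{lip}(\psi_q-A_{qp}\psi_p)\le\eta.\tag{1}$$

A $C^r$ triangulation is a homeomorphism $|K|\to M$ that is a $C^r$ immersion on every closed simplex.

**Proposition 3.** A manifold with a flat atlas has a $C^r$ triangulation with at most $\kappa^{31n}|P|$ simplices, and at most $\kappa^{33n}$ at each vertex.

Sections 3–6 prove this. We first record some elementary facts.

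The image of $\psi_p$ contains $B(0,R/3)$, since its intersection with that ball is nonempty, open and relatively closed. By packing in a chart, a closed ball of radius $R/2$ contains at most $(20R)^n$ points of $P$. Each $B(p,1/4)$ has $n$-dimensional Hausdorff measure at least $(8\sqrt n)^{-n}$, so
$$|P|\le\kappa^n\operatorname{vol}(M).\tag{2}$$

A **probe** is a pair $b=(p,u)$ with $p\in P$, $u\in(\delta/\sqrt n)\mathbb Z^n$ and $|u|\le4$. The connected open sets $U_b=\psi_p^{-1}(B(u,\delta))\subset B(p,11)$ cover $M$. For $q\sim p$ put $b_q=A_{qp}u$. Then
$$|\psi_q-b_q|\le2\delta\quad\text{on }U_b.\tag{3}$$
Each $p$ has at most $(9\sqrt n/\delta)^n$ probes. Hence there are at most $\kappa^{27n}|P|$ probes, and at most $\kappa^{29n}$ of the sets $U_b$ meet any ball of radius $R/3$.

We use this special case of the Lovász local lemma and its algorithmic version [MT].

**Local lemma.** Consider finitely many bad events determined by independent random variables. Suppose each has probability at most $\kappa^{-30n}$ and shares variables with at most $\kappa^{29n}$ events, itself included. Then some outcome avoids all of them. Resampling finds one, and the expected number of resamplings is at most the number of events.

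## 3. A cover of polynomial multiplicity

A **candidate** is a pair $j=(p_j,z_j)$ with $p_j\in P$, $z_j\in w\mathbb Z^n$ and $|z_j|\le R/100$. Put
$$\psi_j=\psi_{p_j}-z_j,\qquad D_j=\{|\psi_j|_\infty<2\},\qquad D_j[t]=\{|\psi_j|_\infty\le t\}.$$
Then $D_j\subset B(p_j,R/20)$, and $\psi_j$ maps $D_j$ onto $(-2,2)^n$. For a probe $b=(p,u)$ with $p\sim p_j$, put $b_j=b_{p_j}-z_j$. Any condition on $b_j$ includes the requirement $p\sim p_j$.

**Lemma 4.** There is a set $J$ of candidates such that, for every probe $b$:

- some $j\in J$ satisfies $|b_j|_\infty\le1-2w$;
- the set $J(b)=\{j\in J:|b_j|_\infty\le1+10w\}$ has at most $m$ elements.

*Proof.* Let $\chi(z)=2^{-\lfloor|z|/\sqrt n\rfloor}$ for $|z|\le R/100$, and $\chi(z)=0$ otherwise. Since $R/\sqrt n\ge\kappa^{3/2}$,
$$|z-z'|\le11\sqrt n\quad\Longrightarrow\quad\chi(z)\le C\chi(z')+\kappa^{-4n}.\tag{4}$$
Summed over the neighbours of a point of $P$, the additive errors in (4) total at most $1/\kappa$.

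Define $\Sigma(p,z)=\sum_{q\sim p}\chi(A_{qp}z)\ge\chi(z)$. For a probe $b=(p,u)$ we have $\Sigma(p,u)\ge1/4$.

We claim that $\Sigma(p_j,z_j)\asymp\Sigma(p,u)$ whenever $|b_j|_\infty\le2$. The points $x=\psi_p^{-1}(u)$ and $\psi_j^{-1}(0)$ are within distance $5\sqrt n$. Any $q$ contributing to either sum is within $R/20$ of $x$, so it is a neighbour of both $p$ and $p_j$. By (1), $|A_{qp_j}z_j-b_q|\le11\sqrt n$. The claim now follows from (4).

Select the candidates independently, with probabilities
$$\kappa^{3/2}(2\kappa)^{-n}\chi(z_j)/\Sigma(p_j,z_j)\le1.$$
For $t\in\{1-2w,1+10w\}$, an axis-parallel cube of half-side $t$ contains $\asymp(2\kappa)^n$ points of $w\mathbb Z^n$. By the claim and (4), the expected number of selected $j$ with $|b_j|_\infty\le t$ is
$$\asymp\kappa^{3/2}\sum_{q\sim p}\chi(b_q)/\Sigma(p,u)=\kappa^{3/2}.$$
So the probability of failure at $b$ is at most
$$e^{-\kappa^{3/2}/C}+(C\kappa^{3/2}/m)^m\le\kappa^{-30n}.$$
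This event involves only candidates $j$ with $U_b\subset D_j$, so the local lemma applies. ∎

Number $J$ as $1,\dots,\nu$. Call $D_j[1-w]$ the **core** of $j$ and $Z_j=D_j[1+3w]$ its **zone**. By (3), the cores cover $M$, and
$$U_b\cap D_j[1+5w]\ne\emptyset\ \Longrightarrow\ j\in J(b)\ \Longrightarrow\ U_b\subset D_j.\tag{5}$$
In particular, each point lies in at most $m$ zones.

If $p_j\sim p_k$, as is the case when $D_j$ meets $D_k$, put $A_{kj}(u)=A_{p_kp_j}(u+z_j)-z_k$. Then (1) holds for $\psi_k-A_{kj}\psi_j$.

**Lemma 5.**

(a) If $g:(-2,2)^n\to\mathbb R^n$ satisfies $|g-\mathrm{id}|\le w/2$ and $\operatorname{lip}(g-\mathrm{id})\le1/2$, then $g$ is bi-Lipschitz and its image contains $[-3/2,3/2]^n$.

(b) If $G:M\to M$ moves points by at most $w/4$, and $\operatorname{lip}(\psi_kG-\psi_k)\le1/4$ on every $D_k$, then $G$ is a locally bi-Lipschitz homeomorphism.

*Proof.* Part (a) follows from convexity of the cube and the contraction principle. For (b), apply (a) to each $\psi_kG\psi_k^{-1}$. Then $G$ is bi-Lipschitz on each $D_k$, and its image contains every core. Two points with the same image are within $w/2$ of each other, so they lie in a common $D_k$ and coincide. ∎

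## 4. Making the charts agree

Choose independent uniform variables in $[0,h]$: one variable $\omega_j^a$ for each $j,a$, and one variable $\xi_{jk}^a$ for each $a$ and each ordered pair $j\ne k$ with $p_j\sim p_k$. Define
$$\square_j=\omega_j+[-1,1]^n,\qquad H_{jk}^a(t)=\frac1L\sum_{l=1}^L(t-\xi_{jk}^a-lh)_+.$$
The function $H_{jk}^a$ vanishes for $t\le h$ and has slope $1$ for $t\ge w+h$. Its slope is always within $2/L$ of $\theta(t)=\min(1,t_+/w)$.

We modify the charts in steps $j=1,\dots,\nu$, starting from $\phi_{k,0}=\psi_k|_{D_k}$. At step $j$ put
$$f_j=\phi_{j,j-1},\qquad s_j=\operatorname{dist}_{\ell_1}(f_j,\square_j),\qquad v_{jk}=\phi_{k,j-1}-A_{kj}f_j.$$
For $k\ne j$, define on $D_j\cap D_k$
$$\phi_{k,j}^a=(A_{kj}f_j)^a+H_{jk}^a(s_j+v_{jk}^a)-H_{jk}^a(s_j).\tag{6}$$
In all other cases put $\phi_{k,j}=\phi_{k,j-1}$. Let $Q_j=f_j^{-1}(\square_j)$.

**Lemma 6.** The following hold for every choice of the variables.

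(a) Step $j$ changes nothing outside $Z_j$.

(b) We have $\phi_{k,j}=A_{kj}f_j$ on $Q_j\cap D_k$.

(c) We have $|\phi_{k,j}-\psi_k|\le2m\eta$ and $\operatorname{lip}(\phi_{k,j}-\psi_k)\le1/\kappa$ on $D_k$. Also $|v_{jk}|\le\delta$.

*Proof.* We prove a refinement of (c) by induction on $j$. If $x$ lies in exactly $i$ of $Z_1,\dots,Z_j$, then for every $k$ with $x\in D_k$,
$$|\phi_{k,j}-\psi_k|(x)\le2i\eta,\qquad\operatorname{lip}_x(\phi_{k,j}-\psi_k)\le i\kappa^{-3}.$$
Assume this for $j-1$, and abbreviate $v=v_{jk}$, $s=s_j$. By (1),
$$|v|\le(4m+1)\eta\le\delta<h,\qquad \operatorname{lip}v\le1,\qquad\operatorname{lip}s\le3\sqrt n.$$
On $D_j\setminus Z_j$ we have $s\ge2w$, so the last two terms of (6) sum to $v^a$. On $Q_j$ we have $s=0$, so they vanish. This proves (a) and (b). Since $Z_j$ is closed, it also gives the induction step at points outside $Z_j$.

Now let $x\in Z_j\cap D_k$, and fix the number $\theta_0=\theta(s(x))\in[0,1]$. The function $H_{jk}^a(t)-\theta_0t$ is $(3/L)$-Lipschitz for $|t-s(x)|\le h$. Hence, near $x$,
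$$\phi_{k,j}=(1-\theta_0)A_{kj}f_j+\theta_0\phi_{k,j-1}+\rho,$$
where
$$|\rho|\le\frac3L|v|\le\eta,\qquad \operatorname{lip}_x\rho\le\frac3L\left(2\sqrt n\operatorname{lip}_xs+\operatorname{lip}_xv\right)\le\frac{21n}L\le\frac{\kappa^{-3}}2.$$
Since $A_{kj}$ is $1$-Lipschitz, (1) shows that the convex combination increases each inductive bound by at most $\eta$. Adding $\rho$ completes the induction. ∎

By Lemma 5(a), applied to $f_j\psi_j^{-1}$, the map $f_j$ is bi-Lipschitz and takes $Q_j$ onto $\square_j$. Also $Q_j\subset Z_j$, and the open set $Q_j^\circ=f_j^{-1}(\operatorname{int}\square_j)$ contains the core of $j$.

We call the following continuous functions **walls**:

- the *grid walls* $f_j^a-\omega_j^a-lh$, for integers $|l|\le1/h$, with index $j$;
- the *ramp walls* $s_j-\xi_{jk}^a-lh$ and $s_j+v_{jk}^a-\xi_{jk}^a-lh$, for $1\le l\le L$, with indices $j,k$.

A wall is **relevant** to a probe $b$ if its indices lie in $J(b)$. By (5), it is then defined on $U_b$. A relevant wall is **active** if it vanishes somewhere on $U_b$.

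**Lemma 7 (weak protection).** The variables can be chosen so that every probe has at most $4n$ active walls.

*Proof.* Fix $b$ and let $j,k\in J(b)$. By (3) and Lemma 6, $|f_j-b_j|\le3\delta$ on $U_b$. Thus both $s_j$ and $s_j+v_{jk}^a$ stay within $\kappa\delta$ of the number $\bar s_j=\operatorname{dist}_{\ell_1}(b_j,\square_j)$. The only random quantity on which $\bar s_j$ depends is $\omega_j$.

Call $\omega_j^a$ *critical* if $b_j^a$ is within $\kappa\delta$ of $\omega_j^a+h\mathbb Z$. Call $\xi_{jk}^a$ *critical* if $\bar s_j$ is within $\kappa\delta$ of $\xi_{jk}^a+h\mathbb Z$. A noncritical variable is the offset of no active wall. A critical variable is the offset of at most two, because $2\kappa\delta<h$.

Reveal the $\omega$'s before the $\xi$'s. Each variable is critical with conditional probability $2\kappa\delta/h=2\kappa^{-20}$. At most $nm^2\le\kappa^5/2$ variables have their indices in $J(b)$. So the probability that at least $2n$ of them are critical is at most
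$$\left(\tfrac12\kappa^5\cdot2\kappa^{-20}\right)^{2n}=\kappa^{-30n}.$$
This event depends only on those variables. If the events for $b$ and $b'$ share a variable, then $U_b$ and $U_{b'}$ lie in a common $D_j$. The local lemma applies. ∎

Fix such a choice, and write $\phi_k=\phi_{k,\nu}$ for the final charts.

## 5. Constructing and counting the simplices

### Convex partitions

A **cell** is a set $V\subset M$ together with a homeomorphism from $\overline V$ onto a compact convex polytope, taking $V$ onto its relative interior. This gives $\overline V$ an affine structure.

A **convex partition** of an open set is a finite partition into cells with the following property. Whenever a cell $V'$ meets $\overline V$, it is contained in $\overline V$, and the inclusion $\overline{V'}\to\overline V$ is affine. We allow $V'$ to be only part of a face.

Let $\mathcal S$ be a family of cells that contains every cell lying in the closure of one of its members. Let $f$ be affine on the closure of each member. **Cutting** replaces each $V\in\mathcal S$ by the nonempty sets among
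$$V\cap\{f<0\},\qquad V\cap\{f=0\},\qquad V\cap\{f>0\}.$$

The result is again a convex partition. Indeed, the closures of these pieces are the subsets of $\overline V$ given by $f\le0$, $f=0$ and $f\ge0$. Every cell in $\overline V$ has also been cut, so $f$ has constant sign on each of its pieces. Such a piece therefore lies in any of these closures that it meets. For cells outside $\mathcal S$ the required property is inherited.

### The construction

We build convex partitions of $W_j=Q_1^\circ\cup\dots\cup Q_j^\circ$, starting from $W_0=\emptyset$. Each cell carries a list of indices. After step $j$ the following will hold.

- **(I1)** If $\overline V$ meets $Z_k$, then $V$ lists $k$.
- **(I2)** If $V$ lists $k$, then $\overline V\subset D_k[1+5w]$ and $\phi_{k,j}$ is affine on $\overline V$.

To cut by a wall, take $\mathcal S$ to consist of the cells that list all its indices, together with the cells in their closures. Pieces inherit lists. Step $j$ has three parts.

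*First, cut by the grid walls of $j$.* This is allowed by (I2) for step $j-1$. Afterwards $s_j$ is affine on the closure of every cell listing $j$.

*Second, cut by the ramp walls of step $j$.* Each is now affine on the closures of the cells listing its indices. Afterwards $\phi_{k,j}$ is affine on $\overline V$ whenever $V$ lists $k$. If $V$ also lists $j$, this follows from (6). Otherwise $\overline V$ misses $Z_j$, and Lemma 6(a) applies.

*Third, replace the interior of $Q_j$.* Divide $\square_j$ into its cubical grid of side $h$. Every cell meeting $Q_j$ lists $j$, so $f_j$ maps it affinely into a single relatively open grid face. Delete the cells contained in $Q_j^\circ$. For each relatively open grid face $\Gamma\subset\operatorname{int}\square_j$, add the cell $f_j^{-1}(\Gamma)$, with the affine structure given by $f_j$.

This gives a convex partition of $W_j$. The closure of a surviving old cell misses the open set $Q_j^\circ$, so it meets no new cell. A cell meeting $f_j^{-1}(\overline\Gamma)$ is mapped affinely into a single grid face, which must be a face of $\overline\Gamma$.

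Let $c_\Gamma$ be the centre of $\Gamma$. Give the new cell $V=f_j^{-1}(\Gamma)$ the list
$$\{k:\ p_k\sim p_j,\ |A_{kj}c_\Gamma|_\infty\le1+4w\}.$$
For $p_k\sim p_j$ we have, on $\overline V$,
$$|\psi_k-A_{kj}c_\Gamma|\le\eta+2m\eta+\sqrt n\,h<w.$$
This gives (I1) and the inclusion in (I2). Lemma 6(b) gives the rest of (I2).

At the end we have a convex partition of $W_\nu=M$. Choose a point in each cell. The boundary of a cell is a union of cells of smaller dimension. In order of increasing dimension, cone its already triangulated boundary from the chosen point.

This identifies $M$ with a simplicial complex $K$. Its simplices correspond to chains $V_0,\dots,V_i$ of distinct cells with $V_{l-1}\subset\overline{V_l}$, where $i\le n$. Every closed cell has diameter less than $1$. By (I1) and (I2), $\phi_k$ is affine on every closed simplex meeting $Z_k$.

### The count

**Lemma 8.** If $x,y\in U_b$ give the same sign in $\{-,0,+\}$ to every wall relevant to $b$, then they lie in the same cell.

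*Proof.* We check that at every stage they are either in the same cell or both uncovered.

If a cut affects a cell meeting $U_b$, then (I2) and (5) show that the wall is relevant. So the cut does not separate $x$ from $y$.

If one of the two points lies in $Q_j^\circ$, then $j\in J(b)$. The signs of the grid walls then put both points in the same new cell. ∎

Consider a chain $V_0,\dots,V_i$ with $V_0\cap U_b\ne\emptyset$, and choose $x_0$ in this intersection. Successively choose $x_l\in V_l\cap U_b$ so close to $x_{l-1}$ that every relevant wall that is nonzero at $x_{l-1}$ has the same sign at $x_l$.

Along $x_0,\dots,x_i$, each relevant wall is zero on an initial segment, possibly empty, and then has a constant nonzero sign. This leaves at most $2n+3$ possibilities for each active wall. The other relevant walls have constant sign on the connected set $U_b$.

By Lemma 8 these signs determine the chain. By Lemma 7 the number of such chains is therefore at most
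$$(n+1)(2n+3)^{4n}\le\kappa^{4n}.\tag{7}$$
Summing over all probes gives at most $\kappa^{31n}|P|$ simplices.

A chain containing a given cell $V$ starts in $\overline V$, and at most $\kappa^{29n}$ sets $U_b$ meet $\overline V$. So each vertex belongs to at most $\kappa^{33n}$ simplices.

## 6. Smoothing the triangulation

Choose a smooth $\kappa$-Lipschitz function $\beta:\mathbb R^n\to[0,1]$ that equals $1$ on $[-1,1]^n$ and is supported in $[-1-2w,1+2w]^n$. Then $\beta_k=\beta\circ\phi_k$ equals $1$ near the core of $k$ and is supported in the interior of $Z_k$.

Put $G_0=\mathrm{id}_M$. Let $G_k=G_{k-1}$ outside $Z_k$, and define $G_k$ on $D_k$ by
$$\psi_kG_k=(1-\beta_k)\psi_kG_{k-1}+\beta_k\phi_k.$$
We claim that if $x$ lies in exactly $i$ of $Z_1,\dots,Z_k$, then for every $l$ with $x\in D_l$,
$$|\psi_lG_k-\psi_l|(x)\le2(m+i)\eta,\qquad\operatorname{lip}_x(\psi_lG_k-\psi_l)\le\kappa^{-1}+i\kappa^{-3}.$$
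In particular the maps are well defined.

For the induction, let $x\in Z_k$. In chart $k$, by Lemma 6(c), the interpolation does not increase the first bound. It increases the second by at most $\operatorname{lip}_x\beta_k\cdot6m\eta\le18\kappa m\eta$.

To pass to chart $l$, apply (1) at $x$ and at $G_k(x)$. Since $\operatorname{lip}_xG_k\le6$, this adds at most $2\eta$ and $7\eta$ to the two bounds. As $18\kappa m\eta+7\eta\le\kappa^{-3}$, the claim follows.

By Lemma 5(b), $G_\nu$ is a locally bi-Lipschitz homeomorphism.

Let $x$ lie in a closed simplex, and choose $k$ with $x$ in its core. Near $x$ we have $G_k=\psi_k^{-1}\phi_k$, which is $C^r$ on that simplex. A later step $l$ either changes nothing near $x$, or has $x\in Z_l$, in which case $\phi_l$ is affine on the simplex. Hence $G_\nu$ is $C^r$ on the simplex.

It is also bi-Lipschitz in the affine coordinates $\phi_k$, so it is an immersion there. Thus $G_\nu:|K|\to M$ is a $C^r$ triangulation. This proves Proposition 3. ∎

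## 7. Proof of Theorem 1

**Upper bound.** We may assume $M$ is connected. Multiply distances by $\kappa^{18}$, so that $|\sec|\le\Lambda=\kappa^{-36}$ and $\operatorname{inj}\ge\kappa^{18}$. Let $P$ be a maximal $1$-separated set, and let $\psi_p=\exp_p^{-1}$ in an orthonormal frame.

Put $p\sim q$ if $d(p,q)\le R/3$. Define $A_{qp}(u)=\psi_q(p)+\mathcal P_{qp}u$, where $\mathcal P_{qp}$ is parallel transport along the minimal geodesic.

We use two standard comparison estimates [BK, §6]; see also [DVW]. On a ball of radius $\varrho\le\frac1{10}\min(\operatorname{inj},\Lambda^{-1/2})$, in operator norm:

- the differential of an exponential map differs from radial parallel transport by at most $C\Lambda\varrho^2$;
- parallel transport around a geodesic triangle differs from the identity by at most $C\Lambda\varrho^2$.

Take $\varrho=2R$. The charts are then $2$-bi-Lipschitz. Using the triangle $pqx$, the differential of $\exp_q^{-1}-A_{qp}\exp_p^{-1}$ has norm at most $C\kappa^{-32}$ at every $x\in B(p,R)$. This function vanishes at $p$, so its norm is at most $C\kappa^{-30}\le\eta$.

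We therefore have a flat atlas. Proposition 3 and (2) give at most
$$\kappa^{31n}\cdot\kappa^n\cdot\kappa^{18n}\operatorname{vol}(M)=\kappa^{50n}\operatorname{vol}(M)$$
simplices, with volume measured in the original metric. They also give the bound at each vertex.

**Lower bound.** Closed oriented hyperbolic $n$-manifolds exist in every dimension $n\ge2$ (Borel). By residual finiteness, they have finite covers with $\operatorname{inj}\ge1$ and arbitrarily large volume.

A geodesic $n$-simplex in hyperbolic space has volume at most $\pi/(n-1)!$. Straightening the fundamental cycle shows that every triangulation of such a manifold has at least $(n-1)!\operatorname{vol}(M)/\pi$ top-dimensional simplices [T, §6.1]. ∎

**Corollary 9.** Every real or complex Grassmannian, and every group $SO(k)$ or $U(k)$, of real dimension $n\geq2$ has a smooth triangulation with $2^{O(n\log n)}$ simplices.

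*Proof.* Their standard metrics satisfy $0\le\sec\le C$, $\operatorname{inj}\ge1/C$ and $\operatorname{diam}\le C\sqrt n$. Bishop's inequality gives $\operatorname{vol}\le C^n$. Rescale by a constant and apply Theorem 1. ∎

Any triangulation has at least $2^n$ simplices in total. So this answers the title question of [GMP] up to a logarithmic factor in the exponent.

## 8. Proof of Theorem 2

Rescale so that $\tau=\kappa^{18}$. The Hausdorff distance is then at most $\varepsilon=\kappa^{-17}$. Let $d$ be Euclidean distance and let $\pi$ be the nearest-point projection onto $M$.

We use the following standard facts [F, BLW]. For $x,y\in M$,
$$\operatorname{dist}(y-x,T_xM)\le\frac{|x-y|^2}{2\tau},\qquad\angle(T_xM,T_yM)\le\frac{C|x-y|}\tau.\tag{8}$$
If $x\in M$ and $|z-x|\le\tau/4$, then $\pi$ is $C^1$ near $z$, and $d\pi_z$ differs from orthogonal projection onto $T_xM$ by at most $C|z-x|/\tau$.

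### The atlas

Choose a maximal $\frac34$-separated subset of $X$. Denote its points by $\hat p$, and let $P$ consist of the points $p=\pi(\hat p)$. The algorithm uses only the $\hat p$. Put $p\sim q$ if $|\hat p-\hat q|\le R/3$.

By (8), projection from $M\cap B(p,R)$ to $p+T_pM$ is $2$-bi-Lipschitz. As in Section 2, it covers the ball of radius $R/3$. Hence every unit vector of $T_pM$ is within $3\varepsilon$ of $X-\hat p$.

We can therefore greedily choose $e_1,\dots,e_n\in X-\hat p$ whose Gram matrix is entrywise within $1/(2n)$ of the identity. At each stage, an approximation to a unit tangent vector orthogonal to the previous choices is admissible.

Every admissible $e_i$ is within $3\varepsilon$ of $T_pM$, by (8). The Gram matrix has eigenvalues at least $1/2$. So the span of the $e_i$ makes an angle at most $\kappa^{-16}$ with $T_pM$.

Let $E_p$ be a matrix whose columns form an orthonormal basis of this span. Put
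$$\Pi_p=E_pE_p^{\mathsf T},\qquad\psi_p(x)=E_p^{\mathsf T}(x-\hat p),\qquad A_{qp}(u)=E_q^{\mathsf T}(\hat p+E_pu-\hat q).$$
By (8), the map $x\mapsto(I-\Pi_p)(x-\hat p)$ on $M\cap B(p,R)$ has norm at most $C\kappa^{-14}$ and Lipschitz constant at most $C\kappa^{-16}$. For $p\sim q$ we also have $\|E_q^{\mathsf T}(I-\Pi_p)\|\le C\kappa^{-16}$. Now
$$(\psi_q-A_{qp}\psi_p)(x)=E_q^{\mathsf T}(I-\Pi_p)\cdot(I-\Pi_p)(x-\hat p)$$
is a product of these two small terms. Thus (1) holds and we have a flat atlas. Apply Sections 3–5 to it.

### A piecewise linear embedding

Put $I_k(u)=\hat p_k+E_{p_k}(u+z_k)$. By the preceding estimates and Lemma 6, on $D_k$,
$$|I_k\phi_k-\mathrm{id}|\le\kappa^{-13},\qquad\operatorname{lip}(I_k\phi_k-\mathrm{id})\le2/\kappa.$$
We patch these maps with a partition of unity, replacing multiplication by a piecewise linear approximation.

Let $g=\kappa^{-8}$. Choose independent uniform variables $c_k^0,c_k^1,\dots,c_k^n\in[w/2,w]$ and $\zeta_k^1,\dots,\zeta_k^n\in[0,g]$. Define
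$$\sigma_k=c_k^0-\sum_a(|\phi_k^a|-1-c_k^a)_+,\qquad S_k=2\kappa\sum_{i\le k}(\sigma_i)_+,$$
$$\lambda_k=\min(S_k,1)-\min(S_{k-1},1).$$
Here $(\sigma_k)_+$ is supported in the interior of $Z_k$ and is extended by zero. Since the cores cover $M$, we have $S_\nu\ge1$. So the $\lambda_k$ form a partition of unity subordinate to the zones, with
$$\operatorname{lip}\lambda_k\le12\sqrt n\,\kappa^3\le\kappa^4/2.$$

Let $\Phi_k^a$ be the piecewise linear interpolant of $t^2/2$ with knots $\zeta_k^a+g\mathbb Z$. Put
$$y_k^a=\tfrac12\big[\Phi_k^a(\phi_k^a+\lambda_k)-\Phi_k^a(\phi_k^a-\lambda_k)\big],\qquad F=\sum_k\big(\lambda_kI_k(0)+E_{p_k}y_k\big).$$
The function $y_k$ vanishes where $\lambda_k$ does, and is extended by zero.

Each coordinate of $y_k-\lambda_k\phi_k$ has absolute value at most $g^2$ and local Lipschitz constant at most $g\kappa^4$. Near any point, at most $m$ indices contribute to
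$$F-\mathrm{id}=\sum_k\lambda_k(I_k\phi_k-\mathrm{id})+\sum_kE_{p_k}(y_k-\lambda_k\phi_k).$$
Hence $|F-\mathrm{id}|\le2\kappa^{-13}$ and
$$\operatorname{lip}(F-\mathrm{id})\le2/\kappa+m\kappa^4\kappa^{-13}+m\sqrt n\,g\kappa^4\le4/\kappa.$$
It follows that $|\pi F-\mathrm{id}|\le4\kappa^{-13}$ and $\operatorname{lip}(\pi F-\mathrm{id})\le5/\kappa$. By Lemma 5(b), $\pi F$ is a homeomorphism. Thus $F$ is an embedding, and $\pi:F(M)\to M$ is a homeomorphism.

Cut the convex partition of $M$ by the following additional walls, one type after another:

1. $\phi_k^a\pm(1+c_k^a)$;
2. $\sigma_k$;
3. $S_k-1$;
4. $\phi_k^a\pm\lambda_k-t$, for $t\in(\zeta_k^a+g\mathbb Z)\cap[-4,4]$.

Walls of types 1, 2 and 4 have index $k$ and are used as in Section 5. After types 1 and 2, every $S_k$ is affine on every closed cell, by (I1). Walls of type 3 cut all cells and count as relevant to all probes. After type 3, every $\lambda_k$ is affine on every closed cell. After type 4, so is $F$.

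Coning as before and applying $F$ gives a linearly embedded complex with underlying set $F(M)$.

### Its size

Fix a probe $b$. Define the *nominal value* of a new relevant wall by substituting $b_k$ for $\phi_k$ when $k\in J(b)$, and omitting the terms with other indices. On $U_b$, each such wall is within $\kappa^4\delta$ of its nominal value. For type 3 the error is at most $\kappa^4\delta/4$.

Associate the walls of types 1, 2 and 4 with the variables $c_k^a$, $c_k^0$ and $\zeta_k^a$, respectively. Call a variable *critical* if one of its walls has nominal value of modulus at most $\kappa^4\delta$. Only critical variables have active walls, and each has at most two.

Reveal the three kinds of variables in the order just given. Each is critical with conditional probability at most $4\kappa^4\delta/g=4\kappa^{-14}$. At most $(2n+1)m\le\kappa^3/4$ variables have index in $J(b)$. So the probability that at least $3n$ of them are critical is at most $\kappa^{-33n}$. By the local lemma, we can avoid this at every probe.

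It remains to count the walls of type 3. Suppose $S_k-1$ and $S_l-1$ are both active, with $k<l$. Then, on $U_b$,
$$2\kappa(\sigma_l)_+\le S_l-S_k\le\kappa^4\delta.$$
So either $l\in J(b)$ and $c_l^0$ is critical, or $S_l=S_{l-1}$ on $U_b$. The active walls of type 3 therefore restrict to at most $3n$ distinct functions on $U_b$.

In all there are at most $4n+6n+3n=13n$ distinct active walls on $U_b$. Lemma 8 holds with the same proof, and (7) holds with $13n$ in place of $4n$. The complex has at most $\kappa^{40n}|P|$ simplices. By (2), this is at most $\kappa^{59n}\operatorname{vol}(M)/\tau^n$.

### Running time

The points $\hat p$, the frames $E_p$ and the maps $A_{qp}$ take $n^{O(1)}N|X|^2$ operations. The bad events in all three applications of the local lemma depend only on these data and the random choices. There are $\kappa^{O(n)}|P|$ events, each testable in time $\kappa^{O(n)}$.

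Store each cell as a polytope in the coordinates of the grid face from which it descends. Store also its list, its affine functions, and the affine inclusions of the cells in its closure. On a new cell the charts are the known maps $A_{kj}$. All later functions are obtained from these by the displayed formulas, so no access to $M$ is needed.

By the proof of Lemma 8, every intermediate partition has $\kappa^{O(n)}|P|$ cells, each incident to $\kappa^{O(n)}$ others. Each cell is described by $\kappa^{O(1)}$ linear constraints, since only walls relevant to a probe meeting it occur. It can therefore be cut by vertex enumeration in time $\kappa^{O(n)}$.

There are $\kappa^{O(n)}|P|$ walls. Scanning all cells for each wall, and then evaluating $F$ at the final vertices, takes $\kappa^{O(n)}N|X|^2$ operations. ∎
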